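\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{S}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Hf}{H_{\mathrm f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Consistency Proof for the Tomonaga--Schwinger Equation of $P(\phi)_2$, and an Interacting Locally Covariant Quantum Field on All Two-Dimensional Globally Hyperbolic Space-Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A locally covariant quantum field theory assigns an algebra of observables to every globally hyperbolic space-time, compatibly with embeddings. Fields with polynomial self-interaction have been constructed in this generality as formal power series, and non-perturbatively on special backgrounds. We construct the $P(\phi)_2$ model non-perturbatively on all globally hyperbolic space-times of dimension two, for every polynomial of degree at least four that is bounded below. We prove local covariance, Einstein causality and the time-slice axiom. There is no cut-off and no smallness assumption. The main step is a consistency proof for the Tomonaga--Schwinger equation of the model: for compact Cauchy surfaces, the equation defines a unitary evolution between any two of them which, up to a phase, does not depend on the interpolating surfaces. In that case we also prove the nonlinear field equation.
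\end{abstract}

\tableofcontents

\section{Introduction}

In flat space-time, the state of a quantum field is a vector $\Psi_t$ attached to the hyperplanes of one Lorentz frame. A curved space-time has no distinguished family of hypersurfaces. One is then led, with Tomonaga \cite{Tom} and Schwinger \cite{Sch}, to a state $\Psi_\Sigma$ for every spacelike Cauchy surface $\Sigma$. Along a family $\Sigma_s$ with deformation vector field $\xi$, it should obey
\begin{equation}\label{formal}
i\partial_s\Psi=H(s)\Psi,\qquad H(s)=\int_{\Sigma_s}T_{\mu\nu}\,\xi^\mu\,d\Sigma^\nu ,
\end{equation}
where $T_{\mu\nu}$ is the stress tensor.

The algebraic counterpart of this picture is the principle of local covariance of Brunetti, Fredenhagen and Verch \cite{BFV}. A theory should be a functor from globally hyperbolic space-times to algebras, satisfying Einstein causality and the time-slice axiom. Free fields are examples, and so are interacting fields in the sense of formal power series \cite{BF00,HW,FV}. To our knowledge it has been open, even in two dimensions, whether a field with polynomial self-interaction exists in this sense beyond perturbation theory. We show that in two dimensions it does.

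\subsection{Many-Fingered Evolution Laws}

Two Cauchy surfaces can be joined in many ways, and \eqref{formal} is meaningful only if all of them lead to the same state. On a two-parameter family of surfaces, \eqref{formal} becomes a multi-time system
\begin{equation}\label{system}
i\partial_1\Psi=H_1\Psi,\qquad i\partial_2\Psi=H_2\Psi .
\end{equation}
Since states are rays, the formal condition for its consistency is
\begin{equation}\label{flat}
\partial_1H_2-\partial_2H_1+i[H_1,H_2]\in\R\cdot 1 .
\end{equation}
For unbounded operators, such an identity does not by itself imply consistency.

Lill, Nickel and Tumulka \cite{LNT} closed this gap for multi-time wave functions in a model with particle creation and an ultraviolet cut-off. They solve one equation at a time, controlling the solution by commutator estimates with a comparison operator. The commutator condition then carries the remaining equations along. Finally, locality lets them advance one part of a configuration while the rest is held fixed. We take over this strategy, with pieces of a Cauchy surface in place of groups of particles.

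\subsection{Model and Goals}

The model is a real scalar field with the equation
\[
\Box_g\phi+\wick{P'(\phi)}=0
\]
on a two-dimensional globally hyperbolic space-time $(M,g)$. The metric need not be stationary, analytic, complete or asymptotically flat. For compact Cauchy surfaces we prove that \eqref{formal} is solvable and consistent (Theorem~\ref{thm1}) and that the field equation holds (Theorem~\ref{thm2}). We then construct the locally covariant theory on all space-times, with compact or non-compact Cauchy surfaces (Theorem~\ref{thm3}).

Without a cut-off, we have no invariant domain of smooth vectors like the one in \cite{LNT}. Moreover, the commutator of $H(s)$ with the free Hamiltonian contains $\wick{\Pi P'(\phi)}$, where $\Pi$ is the momentum field, and the energy does not control this term. We therefore let the comparison operator move with the surface: it is the \emph{interacting} Hamiltonian of the current surface. The singular terms then cancel. All that is needed beyond quadratic form estimates is the regularity of the eigenvectors of this operator.

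\subsection{Motivation}

Most constructions of interacting fields pass through imaginary time, which is not available for a general Lorentzian metric. The Hamiltonian method works in real time but singles out a foliation. It therefore gives a theory attached to the space-time itself only after one has shown that the foliation is irrelevant, and this is a multi-time consistency problem. Solving it shows that the axioms of \cite{BFV} are compatible with a nonlinear field equation at any coupling strength.

\subsection{Comparison to Prior Works}

The $P(\phi)_2$ model on Minkowski space is due to Glimm and Jaffe; see \cite{GJ,Sim}. Its Lorentz covariance was proved in \cite{CJ,Ros} by means of commutators of local energy densities, a precursor of our Lemma~\ref{lem:comm}. Time-dependent couplings in a fixed Lorentz frame are treated in \cite{Schl}.

The closest results on curved backgrounds concern special classes of metrics. On de Sitter space, the model was constructed by Figari, H{\o}egh-Krohn and Nappi \cite{FHN} and developed by Barata, J\"akel and Mund \cite{BJM,JM}, who established the Haag--Kastler axioms there. The sine-Gordon model on that space is treated in \cite{CFM}. Static backgrounds are studied in \cite{JR}, and asymptotically flat metrics by Dimock \cite{Dim} and by G\'erard and Panati \cite{GP}. The preface of \cite{BJM} surveys the situation and calls for non-perturbative methods on general space-times. Two other approaches are of a different nature. Conformal field theories can be placed on two-dimensional space-times by conformal invariance \cite{BGS}. The $C^*$-algebras of \cite{BuF,BDFR} are defined for general Lagrangians by generators and relations, which leaves open the construction of interacting fields on a Hilbert space.

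For \emph{free} fields in two flat dimensions, evolution between arbitrary Cauchy surfaces was analyzed by Kucha\v r \cite{Kuc} and shown to be unitary by Torre and Varadarajan \cite{TV1}. Theorem~\ref{thm1} adds both self-interaction and curvature. The formal algebra behind \eqref{flat} is that of Dirac and Teitelboim \cite{Dir,Tei}. Our analytic tools are variants of the commutator theorems of \cite{FL,Fro} and of Friedrichs mollification. A homotopy argument like that of Lemma~\ref{lem:consist} is used for Lie group representations in \cite{TL}.

Section~\ref{sec:model} defines the model, and Section~\ref{sec:results} states the results. Section~\ref{sec:single} treats one family of surfaces, Section~\ref{sec:multi} proves consistency, and Section~\ref{sec:cov} builds the functor. Section~\ref{sec:concl} lists what remains open.

\section{The Physical Model}\label{sec:model}

\subsection{Space-Times and Slices}

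A \emph{space-time} is a smooth, connected, oriented, time-oriented, globally hyperbolic Lorentzian manifold $(M,g)$ of signature $(+,-)$. A \emph{Cauchy curve} is a smooth spacelike Cauchy surface $\Sigma$. Such curves exist, and $M\cong\R\times\Sigma$ \cite{BS}. They meet every inextendible causal curve exactly once \cite[Ch.~14]{ON}. We call $M$ \emph{closed} if $\Sigma$ is a circle and \emph{open} if it is a line.

Spacelike curves are oriented to the right, as determined by the two orientations of $M$. All parametrizations, embeddings and diffeomorphisms of curves are taken to preserve orientation. An \emph{arc} is a curve diffeomorphic to $[0,1]$. Put $\T=\R/2\pi\Z$. A \emph{slice} of a closed space-time is a parametrization $X:\T\to M$ of a Cauchy curve.

Locally $g=\Theta^2(dt^2-dz^2)$, with $\partial_t$ pointing to the future and $\partial_z$ to the right. The linear map $*$ exchanging $\partial_t$ and $\partial_z$ is independent of these coordinates. For a smooth family $X_s(x)$ of parametrized spacelike curves, define $\varrho>0$, the lapse $n$ and the shift $m$ by
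\begin{equation}\label{lapse}
\varrho^2=-g(X',X'),\qquad \partial_sX=n\,{*X'}+m\,X',
\end{equation}
where $X'=\partial_xX$. The lapse may vanish or change sign.

Fix an even integer $d\ge4$. A \emph{potential} on $M$ is a polynomial
\[
P(p,u)=\sum_{k=0}^d\lambda_k(p)\,u^k,\qquad \lambda_k\in C^\infty(M,\R),\quad\lambda_d>0 .
\]
It includes the mass term and any coupling to the curvature.

\subsection{Fields and Wick Polynomials}

Let $\sH$ be the bosonic Fock space over $\ell^2(\Z)$, with vacuum $\Omega$ and number operator $N$. Put $\omega_k=\sqrt{1+k^2}$, $\Hf=d\Gamma(\omega)$, and
\[
\phi(x)=\sum_k\frac{a_ke^{ikx}+a_k^\dagger e^{-ikx}}{\sqrt{4\pi\omega_k}},\qquad
\Pi(x)=-i\sum_k\sqrt{\frac{\omega_k}{4\pi}}\bigl(a_ke^{ikx}-a_k^\dagger e^{-ikx}\bigr).
\]
Let $\cP$ be the Fr\'echet space of polynomials $q(x,u)$ of degree at most $d$ in $u$ with coefficients in $C^\infty(\T,\R)$. Let $\cP_+$ be the open subset on which the coefficient of $u^d$ is strictly positive. For $n,m\in C^\infty(\T,\R)$ and $q\in\cP$ set
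\[
K(n,m)=\int_\T\wick{\tfrac n2(\Pi^2+\phi'^2)+m\,\Pi\phi'}\,dx,\qquad
V(q)=\int_\T\wick{q(x,\phi(x))}\,dx ,
\]
where the colons denote normal ordering in $\sH$. By \eqref{bounds} below, these are symmetric operators on
\[
\sD=\operatorname{dom}\Hf\cap\bigcap_k\operatorname{dom}N^k .
\]
For symmetric $A,B$ on $\sD$, the symbol $i[A,B]$ means the form $i\langle A\chi,B\psi\rangle-i\langle B\chi,A\psi\rangle$.

For $h,f\in C^\infty(\T,\R)$ let $W(h,f)=\exp i(\phi(f)-\Pi(h))$. These Weyl operators act irreducibly. For an arc $I\subset\T$, let $\sB(I)$ be the von Neumann algebra generated by those with $h,f$ supported in the interior of $I$.

\subsection{The Tomonaga--Schwinger Equation}

For a polynomial $F(p,u)$ with smooth coefficients on $M$, define
\begin{equation}\label{qX}
q_X[F](x,u)=\varrho(x)^2\exp\Bigl(\frac{\log\varrho(x)}{4\pi}\,\partial_u^2\Bigr)F(X(x),u).
\end{equation}
The exponential is a finite sum. Normal ordering subtracts the singularity $-\frac1{2\pi}\log|x-y|$, and the exponential replaces $|x-y|$ by the proper distance $\varrho|x-y|$. This is the two-dimensional form of local Wick ordering \cite{HW}. Along a smooth path of slices $X_s$, $0\le s\le 1$, our version of \eqref{formal} is
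\begin{equation}\label{TS}
i\partial_s\Psi=H(s)\Psi,\qquad H=K(n,m)+V(nq),
\end{equation}
with $n,m$ from \eqref{lapse} and $q=q_{X_s}[P]\in\cP_+$.

\section{Results}\label{sec:results}

\subsection{Admissible Initial Data}

For $q\in\cP_+$, let $Q$ be the form domain of $\Hf+V(q)$. By Lemma~\ref{lem:forms}, this space of finite-energy vectors does not depend on $q$. We write $Q\subset\sH\subset Q^*$ and regard bounded forms on $Q$ as operators $Q\to Q^*$.

A curve $\psi(s)$ is \emph{regular} if it is bounded in $Q$ and Lipschitz in $Q^*$. It is then weakly continuous in $Q$ and almost everywhere differentiable in $Q^*$. A \emph{solution} of \eqref{TS} is a regular curve that satisfies it in $Q^*$ for almost every $s$.

\subsection{Theorems About Many-Fingered Evolution}

\begin{theorem}\label{thm1}
Let $M$ be closed, $P$ a potential, and $X_s$ a smooth path of slices. For every $\Psi_0\in Q$, \eqref{TS} has a unique solution $\Psi_s=U(s,0)\Psi_0$. The operator $U=U(1,0)$ extends to a unitary on $\sH$ with $UQ=Q$. Moreover:
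\begin{enumerate}
\item[(a)] Two paths with the same end points give the same $U$ up to a phase factor. This factor does not depend on $P$.
\item[(b)] If $X_s$ is independent of $s$ on an arc $I$, then $U$ commutes with $\sB(I)$. If $X_s$ is independent of $s$ outside a compact subset of the interior of $I$, then $U\in\sB(I)$.
\item[(c)] If $X_1=X_0\circ y$ for a diffeomorphism $y$ of $\T$, then
\begin{equation}\label{diff}
U\,W(h,f)\,U^*=W\bigl(h\circ y,\;y'\,(f\circ y)\bigr).
\end{equation}
\end{enumerate}
\end{theorem}

Let $F(p,u)$ have degree at most $d$ and coefficients in $C_c^\infty(M,\R)$. Define a form on $Q$ by
\[
\Phi[F]=\int_0^1U(s,0)^*\,V\bigl(n\,q_{X_s}[F]\bigr)\,U(s,0)\,ds .
\]
Since $n\varrho^2\,ds\wedge dx$ is the pull-back of the volume form, this is the Heisenberg field $\wick{F(p,\phi(p))}$ integrated over the region between $X_0$ and $X_1$.

\begin{theorem}\label{thm2}
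In the setting of Theorem~\ref{thm1}, $\Phi[F]$ depends on the path only through its end points. For every $f\in C_c^\infty(M,\R)$ that vanishes near $X_0(\T)\cup X_1(\T)$,
\[
\Phi\bigl[(\Box_gf)\,u+f\,\partial_uP\bigr]=0 .
\]
\end{theorem}

\subsection{Theorem About Local Covariance}

We first attach algebras to abstract curves, as is done for conformal nets in \cite{BDH}. Regard $h$ as a function and $f\,dx$ as a one-form. Given an arc $I$, embed it in $\T$ and let $\sA(I)$ be the algebra $\sB$ of the image, with generators labeled by the pairs $(h,f\,dx)$ on $I$. Two embeddings differ by a diffeomorphism of $\T$. By \eqref{diff}, the resulting algebras are related by a unique normal isomorphism matching the generators, and we identify them through it. In the same way, a circle $\Sigma$ carries the algebra $\sA(\Sigma)$ of all bounded operators on $\sH$. For a line $\Sigma$, let $\sA(\Sigma)$ be the $C^*$-inductive limit of the $\sA(I)$ over the arcs $I\subset\Sigma$.

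An \emph{arc in $M$} is a spacelike acausal arc. A \emph{local move} from $I$ to $\tilde I$ is a smooth family $X_s:I_0\to M$ of parametrized arcs in $M$, independent of $s$ near the ends of $I_0$, with $X_0(I_0)=I$ and $X_1(I_0)=\tilde I$. Embed $I_0$ in $\T$, extend $n,m$ by zero, and extend $q$ smoothly within $\cP_+$. The operator $H$ in \eqref{TS} does not depend on the last choice. By Lemmas~\ref{lem:exist} and \ref{lem:local}, its propagator $U$ exists and lies in $\sB(I_0)$. Through the parametrizations $X_0$ and $X_1$, the map $\Ad U:A\mapsto UAU^*$ becomes an isomorphism
\begin{equation}\label{theta}
\theta:\sA(I)\to\sA(\tilde I).
\end{equation}
Section~\ref{sec:adjacent} shows that $\theta$ does not depend on the embedding of $I_0$.

A \emph{morphism} $\iota:(M,P)\to(M',P')$ is an isometric embedding that preserves both orientations, has causally convex image, and satisfies $P'(\iota(p),u)=P(p,u)$. For one fixed polynomial with constant coefficients, this gives the category of \cite{BFV} in dimension two. We identify $\sA(I)$ with $\sA(\iota I)$ through $\iota$.

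\begin{theorem}\label{thm3}
There is a covariant functor $\sA$ from space-times with potential to unital $C^*$-algebras with injective unital $*$-homomorphisms that has the following properties.
\begin{enumerate}
\item[(a)] Einstein causality: if $\iota_1:M_1\to M$ and $\iota_2:M_2\to M$ have causally disjoint images, then the ranges of $\sA(\iota_1)$ and $\sA(\iota_2)$ commute.
\item[(b)] Time-slice axiom: if the image of $\iota:M\to M'$ contains a Cauchy surface of $M'$, then $\sA(\iota)$ is an isomorphism.
\item[(c)] Cauchy data: for the arcs $I$ in $M$ there are embeddings $j_I:\sA(I)\to\sA(M)$, compatible with inclusions, with $\sA(\iota)j_I=j_{\iota I}$. For each Cauchy curve $\Sigma$, those with $I\subset\Sigma$ extend to an isomorphism $j_\Sigma:\sA(\Sigma)\to\sA(M)$.
\item[(d)] Dynamics: $j_{\tilde I}\,\theta=j_I$ for every local move. For closed $M$, the map $j_{\tilde\Sigma}^{-1}j_\Sigma$ is $\Ad U$, with $U$ from Theorem~\ref{thm1} for any path from $\Sigma$ to $\tilde\Sigma$.
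\end{enumerate}
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item {\it Flat cylinder.} On $\R\times\T$ take $X_s(x)=(s,x)$ and $P=\frac12u^2+P_{\rm int}(u)$. Then $H=\Hf+V(P_{\rm int})$ is the standard $P(\phi)_2$ Hamiltonian in a periodic box, and the functor represents time translations by $\Ad e^{itH}$.
\item {\it The phase.} It comes from the Schwinger term of the free field \cite{Kuc,TV1}. It cancels in $\Ad U$, and also in the relative evolution $U_P^*U_{\tilde P}$ of two potentials.
\item {\it States.} Every $\sA(M)$ has states that are normal on the algebra of each arc. For closed $M$, take vector states on $\sH$. For open $M$, first embed a Cauchy curve in $\T$.
\item {\it Dimension.} In higher dimensions, unitary evolution between arbitrary Cauchy surfaces on a fixed Fock space fails even for free fields \cite{TV2}.
\end{enumerate}

\subsection{Lemmas About Single-Time Evolution}

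The following lemmas involve no geometry.

\begin{lemma}[Energy space]\label{lem:forms}
For $q\in\cP_+$, the self-adjoint closure of $\Hf+V(q)$ is bounded below and has compact resolvent, and its eigenvectors lie in $\sD$. Its form domain $Q$ contains $\sD$ densely and is independent of $q$, up to equivalence of norms. The maps $K$ and $V$ are continuous from $C^\infty(\T,\R)^2$ and $\cP$ into the bounded forms on $Q$.
\end{lemma}

For two pairs $(n_1,m_1)$ and $(n_2,m_2)$ put
\begin{align*}
n_{12}&=n_2m_1'+m_2n_1'-n_1m_2'-m_1n_2',\\
m_{12}&=n_2n_1'+m_2m_1'-n_1n_2'-m_1m_2'.
\end{align*}
For $q\in\cP$ put $L_mq=\partial_x(mq)+\frac{m'}{4\pi}\partial_u^2q$, where $\partial_x$ acts on the coefficients.

\begin{lemma}[Commutators]\label{lem:comm}
Let $H_a=K(n_a,m_a)+V(n_aq)$ for $a=1,2$, with the same $q\in\cP$. Then, on $\sD$,
\begin{equation}\label{comm}
i[H_1,H_2]=K(n_{12},m_{12})+V\bigl(L_{m_2}(n_1q)-L_{m_1}(n_2q)\bigr)+c_{12}.
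\end{equation}
The number $c_{12}\in\R$ depends continuously on the $n_a,m_a$ and does not depend on $q$.
\end{lemma}

By \emph{data} we mean any smooth family $(n,m,q)_s$, $0\le s\le1$, with $q_s\in\cP_+$. Data determine $H(s)$ by \eqref{TS}. Dots denote derivatives in the parameter.

\begin{lemma}[Existence]\label{lem:exist}
For any data, any $s_0$ and any $\psi\in Q$, there is a unique solution $U(s,s_0)\psi$ with value $\psi$ at $s_0$. The $U(s,s_0)$ are unitary on $\sH$ and uniformly bounded on $Q$ and $Q^*$.

Let the data depend smoothly on a further parameter $r$ in a compact interval, write $U_r=U_r(1,0)$, and let $\chi(r),\psi(r)$ be regular. Then $\langle\chi,U_r\psi\rangle$ is Lipschitz in $r$. Wherever $\chi$ and $\psi$ are differentiable in $Q^*$, its derivative is
\begin{equation}\label{param}
\langle\dot\chi,U_r\psi\rangle+\langle\chi,U_r\dot\psi\rangle
-i\int_0^1\bigl\langle U_r(s,1)\chi,(\partial_rH)\,U_r(s,0)\psi\bigr\rangle\,ds .
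\end{equation}
\end{lemma}

\begin{lemma}[Heisenberg equation]\label{lem:heis}
Let $A(s)$ be a smooth family of bounded forms on $Q$, given on $\sD$ by symmetric operators. Suppose $i[H,A]=B$ on $\sD$, where $B(s)$ is a continuous family of bounded forms on $Q$. Then any two solutions satisfy
\[
\langle\chi,A\psi\rangle\Big|_{s=0}^{s=1}=\int_0^1\langle\chi,(\dot A+B)\psi\rangle\,ds .
\]
\end{lemma}

\begin{lemma}[Locality]\label{lem:local}
Let $U=U(1,0)$ belong to some data.
\begin{enumerate}
\item[(a)] If all $n_s,m_s$ vanish on the supports of $h$ and $f$, then $U$ commutes with $W(h,f)$.
\item[(b)] If all $n_s,m_s$ are supported in a compact subset $Z$ of the interior of an arc $I$, then $U\in\sB(I)$.
\item[(c)] If $n=0$ and $m=\dot y/y'$ for a smooth family of diffeomorphisms with $y_0=\mathrm{id}$, then \eqref{diff} holds with $y=y_1$.
\end{enumerate}
\end{lemma}

\section{Proofs: Single-Time Evolution}\label{sec:single}

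Let $\sD_0$ be the space of finite-particle vectors with rapidly decreasing wave functions. It is invariant under the fields smeared with smooth functions. It contains the occupation number basis, whose span is dense in $\sD$ for the norm
\[
\|\psi\|_\sD=\|(\Hf+1)\psi\|+\|N^{d/2}\psi\| .
\]

\subsection{The Energy Space}

We quote the following classical facts from \cite{SHK} and \cite[Chs.~I and V]{Sim}. Realize $\sH$ as $L^2(\mu)$, where $\mu$ is the Gaussian distribution of $\phi$ in the vacuum.
\begin{enumerate}
\item[(F1)] For $q\in\cP$, $V(q)$ is a Wick polynomial with square summable kernels. It acts as multiplication by an element of a finite sum of Wiener chaoses, which lies in every $L^p$ with $p<\infty$. On $\sD_0$ it is the strong limit of the same expression with a mollified field.
\item[(F2)] For $q\in\cP_+$, $e^{-V(q)}$ lies in every $L^p$ with $p<\infty$. Consequently $\Hf+V(q)$ is bounded below and essentially self-adjoint on $\operatorname{dom}\Hf\cap\operatorname{dom}V(q)$. For each $p<\infty$, its semigroup maps $L^2$ into $L^p$ at sufficiently large times.
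\end{enumerate}
The $x$-dependence of $q$ is harmless in (F2), because the leading coefficient is bounded away from zero; compare \cite[Sec.~8.6]{GJ} and \cite{GP}.

\begin{proof}[Proof of Lemma~\ref{lem:forms}]
The operator $K(n,m)$ is the sum of a term $d\Gamma(b)$, a term creating two particles, and the adjoint of the latter. We have
\[
|b_{kl}|\le C\sqrt{\omega_k\omega_l}\,\bigl(|\hat n|+|\hat m|\bigr)(k-l),\qquad \omega_k\le(1+|k-l|)\,\omega_l .
\]
Hence $\omega^{-1/2}b\,\omega^{-1/2}$ and $b\,\omega^{-1}$ are bounded, so $d\Gamma(b)$ is bounded relative to $\Hf$ as a form and as an operator. The kernel of the pair term is a linear combination of
\[
\hat n(k+l)\,\frac{\omega_k\omega_l+kl}{\sqrt{\omega_k\omega_l}}\qquad\text{and}\qquad
\hat m(k+l)\,\frac{\omega_kl+\omega_lk}{\sqrt{\omega_k\omega_l}} .
\]
It is square summable, since $|\omega_kl+\omega_lk|\le\omega_k\omega_l+kl\le1+\frac12(k+l)^2$. With (F1) and the usual number estimates we obtain
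\begin{equation}\label{bounds}
\pm K(n,m)\le C(\Hf+1),\qquad \|K(n,m)\psi\|+\|V(q)\psi\|\le C\|\psi\|_\sD ,
\end{equation}
with $C$ controlled by finitely many derivatives of $n,m,q$.

Let $q\in\cP_+$, and let $R_q$ be the closure of $\Hf+V(q)$. By (F2) applied to $2q$, we have $\Hf\le2R_q+C$. Since $\Hf$ has compact resolvent, so does $R_q$.

Let $R_q\psi=E\psi$. By (F2), $\psi$ lies in every $L^p$ with $p<\infty$, so $V(q)\psi\in L^2$. Testing against $\sD_0$, which is a core for $\Hf$, gives $\psi\in\operatorname{dom}\Hf$ and
\begin{equation}\label{boot}
\psi=(\Hf+1)^{-1}\bigl(E+1-V(q)\bigr)\psi .
\end{equation}
Put $\mathbb D^k=\bigcap_{2\le p<\infty}(N+1)^{-k/2}L^p$. By Meyer's inequalities \cite[Sec.~1.5]{Nua}, $\mathbb D^k$ consists of the functions whose Malliavin derivatives up to order $k$ lie in all these $L^p$. It is thus an algebra, and it contains $V(q)$. Next,
\[
(\Hf+1)^{-1}=\int_0^\infty e^{-t(N+1)}\,\Gamma(e^{-t(\omega-1)})\,dt .
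\]
The second factor commutes with $N$ and is a contraction on $L^p$ \cite[Ch.~I]{Sim}. The symmetric Markov semigroup $e^{-tN}$ is bounded and analytic on $L^p$ \cite[Ch.~III]{Ste}, so
\[
\|(N+1)^{1/2}e^{-t(N+1)}\|_{p\to p}\le C_p\,t^{-1/2}e^{-t/2}.
\]
Therefore $(\Hf+1)^{-1}$ maps $\mathbb D^k$ into $\mathbb D^{k+1}$. By \eqref{boot} and induction, $\psi$ lies in every $\mathbb D^k$, and hence in $\sD$.

It follows that $\sD$ is a core for $R_q$, and by \eqref{bounds} so is $\sD_0$. For $\tilde q\in\cP$ and small $\eps>0$ we have $q\pm\eps\tilde q\in\cP_+$. Thus (F2) gives $\pm\eps V(\tilde q)\le R_q+C$ on $\sD_0$. Together with $\Hf\le2R_q+C$, this shows that all the form norms are equivalent and that $K(n,m)$ and $V(\tilde q)$ are bounded on $Q$. Their matrix elements on $\sD_0$ are continuous in $n,m,\tilde q$, so the closed graph theorem yields norm continuity.
\end{proof}

\subsection{Commutators}

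\begin{proof}[Proof of Lemma~\ref{lem:comm}]
By \eqref{bounds} it suffices to work on $\sD_0$. The two $V$ terms commute, being multiplication operators.

\emph{Two $K$ terms.} Write $K_a=K(n_a,m_a)$ and $\delta_a=i[K_a,\cdot\,]$. On smeared fields,
\begin{equation}\label{lin}
\delta_a\phi=n_a\Pi+m_a\phi',\qquad\delta_a\Pi=(n_a\phi'+m_a\Pi)' .
\end{equation}
Substitution shows that $\delta_1\delta_2-\delta_2\delta_1$ acts on $\phi$ and $\Pi$ by the same formulas with $(n_{12},m_{12})$. By the Jacobi identity, the form $i[K_1,K_2]-K(n_{12},m_{12})$ commutes with all $a_k$ and $a_k^\dagger$. Evaluating it on the occupation number basis shows that it is a multiple of the identity. The multiple is $c_{12}=-2\operatorname{Im}\langle K_1\Omega,K_2\Omega\rangle$.

\emph{Mixed terms.} Let $K=K(n,m)$, $A=\phi(f)$, and $\delta A=i[K,A]=\Pi(nf)+\phi'(mf)$. Since $[A,\delta A]$ is a scalar, $i[K,w(A)]=\frac12\{\delta A,w'(A)\}$ for every polynomial $w$. Wick's theorem then gives
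\begin{equation}\label{wickcomm}
i\bigl[K,\wick{w(A)}\bigr]=\wick{\delta A\;w'(A)}+\operatorname{Re}\langle\Omega,\delta A\,A\,\Omega\rangle\,\wick{w''(A)} .
\end{equation}
The covariance of $\phi$ is $\gamma(x)=\sum_ke^{ikx}/(4\pi\omega_k)$. It is even, and it equals $-\frac1{2\pi}\log|2\sin\frac x2|$ plus a $C^1$ function, because $\omega_k^{-1}-|k|^{-1}=O(|k|^{-3})$. The $\Pi$ term contributes nothing to the real part in \eqref{wickcomm}, so
\[
\operatorname{Re}\langle\Omega,\delta A\,A\,\Omega\rangle=\frac12\iint\bigl(m(y)-m(z)\bigr)\gamma'(y-z)f(y)f(z)\,dy\,dz .
\]
The kernel $(m(y)-m(z))\gamma'(y-z)$ is continuous, with value $-m'/2\pi$ on the diagonal. Let $f$ run through a non-negative approximate identity centered at $x$. The last expression then tends to $-m'(x)/4\pi$, uniformly in $x$.

Take $w=q(x,\cdot)$ in \eqref{wickcomm} and integrate over $x$. The left side converges by (F1). On the right we may pass to the limit because matrix elements of normal products on $\sD_0$ are smooth in all positions. Integrating $\wick{m\phi'\partial_uq}$ by parts, we find
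\[
i[K(n,m),V(q)]=\int\wick{n\,\Pi\,\partial_uq(x,\phi)}\,dx-V(L_mq)
\]
as forms on $\sD_0$. In $i[K_1,V(n_2q)]-i[K_2,V(n_1q)]$, both terms containing $\Pi$ have the coefficient $n_1n_2$, so they cancel. This proves \eqref{comm}.
\end{proof}

\subsection{Existence and the Heisenberg Equation}

Given data, we use the comparison operator
\[
R(s)=K(1,0)+V(q_s)+b_0=\Hf+V(q_s-\tfrac12u^2)+b_0 .
\]
Here $q_s-\frac12u^2\in\cP_+$ because $d\ge4$. By Lemma~\ref{lem:forms}, $H(s)$ and $R(s)$ are smooth families of bounded forms on $Q$. By compactness we can fix $b_0$ so that $R(s)\ge1$ and the norms $\|R(s)^{1/2}\cdot\|$ are uniformly equivalent. Since $R-b_0$ and $H$ are built from the same $q$, Lemma~\ref{lem:comm} shows that
\[
G(s)=i[H(s),R(s)]
\]
extends from $\sD$ to a continuous family of bounded forms on $Q$.

Let $J=(1+\eps R(s))^{-1}$. By the spectral theorem, $J:Q\to Q$ and $\eps J:Q^*\to Q$ are bounded uniformly in $\eps$ and $s$. As $\eps\to0$, they tend strongly to $1$ and $0$, respectively. Also $\dot J=-\eps J\dot RJ$.

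The span $\mathcal E$ of the eigenvectors of $R(s)$ lies in $\sD$, is dense in $Q$, and satisfies $J\mathcal E=\mathcal E$. On $\mathcal E$, the definition of $G$ gives
\begin{equation}\label{HJ}
i(HJ-JH)=-\eps JGJ .
\end{equation}
By density, \eqref{HJ} holds as an identity of maps $Q\to Q^*$. In particular, $HJ$ maps $Q$ boundedly into $Q$.

\begin{proof}[Proof of Lemma~\ref{lem:exist}]
For regular curves, $\langle\chi(s),\psi(s)\rangle$ is Lipschitz and obeys the product rule almost everywhere. Indeed, each difference quotient converges in the norm of $Q^*$, while its partner converges weakly in $Q$. Thus the inner product of two solutions is constant, which proves uniqueness.

The operator $JHJ$ is bounded on $Q$ and continuous in $s$. So $i\dot\psi_\eps=JHJ\psi_\eps$ with $\psi_\eps(s_0)=\psi$ has a solution in $Q$. It satisfies
\[
\frac d{ds}\langle\psi_\eps,R\psi_\eps\rangle=\langle\psi_\eps,(\dot R+JGJ)\psi_\eps\rangle\le C\langle\psi_\eps,R\psi_\eps\rangle
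\]
with $C$ independent of $\eps$. Here we used $i[JHJ,R]=JGJ$, which holds on $\mathcal E$ and extends to $Q$. Hence $\psi_\eps$ is uniformly bounded in $Q$ and uniformly Lipschitz in $Q^*$.

The embedding $Q\subset Q^*$ is compact. By the Arzel\`a--Ascoli theorem, a subsequence converges to a regular curve $\psi(s)$, weakly in $Q$ for each $s$. Then $J\psi_\eps(s)$ has the same weak limit. For $\chi\in Q$ we can therefore pass to the limit in
\[
\langle\chi,\psi_\eps(s)-\psi\rangle=-i\int_{s_0}^s\langle J\chi,HJ\psi_\eps\rangle .
\]
So $\psi(s)$ is a solution, and $\|\psi(s)\|_Q\le C\|\psi\|_Q$. The maps $U(s,s_0)$ preserve inner products and have inverses $U(s_0,s)$. They are thus unitary, and bounded on $Q^*$ by duality.

With a parameter $r$, all these bounds are uniform. The product rule gives, for fixed $\chi,\psi\in Q$,
\[
\langle\chi,(U_{\tilde r}-U_r)\psi\rangle=-i\int_0^1\bigl\langle U_r(s,1)\chi,(H_{\tilde r}-H_r)\,U_{\tilde r}(s,0)\psi\bigr\rangle\,ds,
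\]
and likewise on subintervals. Hence $U_r(s,0):Q\to Q^*$ is Lipschitz in $r$, and $r\mapsto U_r(s,0)\psi(r)$ is regular. Split the increment of $\langle\chi(r),U_r\psi(r)\rangle$ into the increments of its three factors. Weak continuity in $Q$ and dominated convergence give \eqref{param}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:heis}]
The curve $J\psi$ is Lipschitz in $Q$. By \eqref{HJ},
\[
\partial_s(J\psi)=-iHJ\psi-T_\eps\psi,\qquad T_\eps=\eps J(G+\dot R)J .
\]
The operators $T_\eps$ are uniformly bounded on $Q$ and tend strongly to zero. The identity
\[
i\langle HJ\chi,AJ\psi\rangle-i\langle AJ\chi,HJ\psi\rangle=\langle J\chi,BJ\psi\rangle
\]
holds for $\chi,\psi\in\mathcal E$. It extends to $Q$ because $HJ$ is bounded on $Q$. Therefore
\[
\frac d{ds}\langle J\chi,AJ\psi\rangle=\langle J\chi,(\dot A+B)J\psi\rangle-\langle T_\eps\chi,AJ\psi\rangle-\langle J\chi,AT_\eps\psi\rangle .
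\]
Integrate over $s$ and let $\eps\to0$, using dominated convergence.
\end{proof}

\subsection{Locality}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
The operator $W=W(h,f)$ preserves $\sD$. The conjugation $W^*\cdot W$ replaces $\phi,\Pi$ by $\phi+h,\Pi+f$ in normal products. By Lemma~\ref{lem:forms}, $W^*RW$ is then a bounded form on $Q$, so $W$ is bounded on $Q$.

(a) Here $W^*HW=H$. So $W$ maps solutions to solutions, and uniqueness gives $UW=WU$.

(b) Identify the one-particle space, as a real space, with the pairs $(h,f)\in H^{1/2}(\T)\oplus H^{-1/2}(\T)$. Araki's duality theorem \cite{Ara} states that the commutant of the Weyl operators of a real subspace is generated by the Weyl operators of its symplectic complement. Apply it to the smooth pairs supported off $Z$. By (a), $U$ belongs to the von Neumann algebra generated by the pairs supported in $Z$. By mollification, these are limits of smooth pairs supported in the interior of $I$. Since $W$ is strongly continuous, $U\in\sB(I)$.

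(c) Put $h_s=h\circ y_s$, $f_s=y_s'(f\circ y_s)$ and $W_s=W(h_s,f_s)$. Then $\dot h=mh'$ and $\dot f=(mf)'$. The Weyl relations give, on $\sD$,
\begin{align*}
iW^*\dot W&=\Pi(\dot h)-\phi(\dot f)+\tfrac12\int(f\dot h-h\dot f)\\
&=\Pi(mh')+\phi'(mf)+\int mfh'=W^*HW-H .
\end{align*}
For $\chi\in\sD_0$ the curve $W_s^*\chi$ is regular. The product rule for $\langle W_s^*\chi,\psi(s)\rangle$ shows that $W_s\psi(s)$ is a solution whenever $\psi(s)$ is. Hence $UW_0=W_1U$.
\end{proof}

\section{Proofs: Multi-Time Evolution}\label{sec:multi}

\subsection{Commutator Conditions}

Consider smooth $n_1,m_1,n_2,m_2$ and $q\in\cP_+$, depending on $(s_1,s_2)\in[0,1]^2$. By Lemma~\ref{lem:comm}, the left side of \eqref{flat} equals $c_{12}$ provided that
\begin{align}
\partial_1(n_2,m_2)-\partial_2(n_1,m_1)+(n_{12},m_{12})&=0,\label{S1}\\
\partial_1(n_2q)-\partial_2(n_1q)+L_{m_2}(n_1q)-L_{m_1}(n_2q)&=0.\label{S2}
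\end{align}
Both equations are local in $x$.

\begin{lemma}\label{lem:structure}
Let $X(s_1,s_2,x)$ be a smooth family of parametrized spacelike curves in $M$. Define $n_a,m_a$ from $\partial_aX$ by \eqref{lapse}, and let $q=q_X[P]$. Then \eqref{S1} and \eqref{S2} hold.
\end{lemma}

\begin{proof}
In conformal coordinates put $X_\pm=(z\pm t)\circ X$ and $v_a=m_a\pm n_a$. Then $X_\pm'>0$, and \eqref{lapse} reads $\partial_aX_\pm=v_aX_\pm'$. Equality of the mixed derivatives gives
\[
\partial_1v_2-\partial_2v_1+v_2v_1'-v_1v_2'=0 .
\]
Since $v_2v_1'-v_1v_2'=m_{12}\pm n_{12}$, this is \eqref{S1}.

Next, $\sigma=\log\varrho=\log\Theta(X)+\frac12\log(X_+'X_-')$ satisfies
\begin{equation}\label{sigma}
\partial_a\sigma-m_a\sigma'-m_a'=n_a\kappa,\qquad
\kappa=d\log\Theta\,(*X')+\tfrac12\bigl(\log(X_+'/X_-')\bigr)' .
\end{equation}
By linearity it suffices to check \eqref{S2} for one monomial $\lambda(p)u^k$. Then $q=\eta w$ with $\eta=\varrho^2\lambda(X)$ and $w=\exp(\sigma\partial_u^2/4\pi)u^k$. Since $\partial_\sigma w=\partial_u^2w/4\pi$, the left side of \eqref{S2} equals
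\begin{multline*}
w\Bigl[\partial_1(n_2\eta)-\partial_2(n_1\eta)+\partial_x\bigl((n_1m_2-n_2m_1)\eta\bigr)\Bigr]\\
+\frac{\eta\,\partial_u^2w}{4\pi}\Bigl[n_2(\partial_1\sigma-m_1\sigma'-m_1')-n_1(\partial_2\sigma-m_2\sigma'-m_2')\Bigr].
\end{multline*}
The second bracket vanishes by \eqref{sigma}. The first vanishes because the two-form
\[
X^*(\lambda\,\mathrm{vol}_g)=\eta\,\bigl[(n_1ds_1+n_2ds_2)\wedge dx+(n_1m_2-n_2m_1)\,ds_1\wedge ds_2\bigr]
\]
is closed.
\end{proof}

\subsection{Consistency}

\begin{lemma}\label{lem:consist}
Assume \eqref{S1} and \eqref{S2}. Let $U_r$ be the propagator of $H_1$ over $0\le s_1\le1$ at $s_2=r$. Let $Y_s$ be the propagator of $H_2$ over $0\le s_2\le1$ at $s_1=s$. Then
\[
U_1Y_0=\exp\Bigl(i\iint c_{12}\,ds_1\,ds_2\Bigr)\,Y_1U_0 .
\]
\end{lemma}

\begin{proof}
Let $\psi(r)$ and $\chi(r)$ solve the second equation of \eqref{system} at $s_1=0$ and $s_1=1$, respectively. Put
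\[
\zeta(r)=\langle\chi(r),U_r\psi(r)\rangle,\qquad \psi_s=U_r(s,0)\psi(r),\qquad \chi_s=U_r(s,1)\chi(r).
\]
By \eqref{param}, for almost every $r$,
\[
\dot\zeta=i\langle\chi_s,H_2\psi_s\rangle\Big|_{s=0}^{s=1}-i\int_0^1\langle\chi_s,(\partial_2H_1)\psi_s\rangle\,ds .
\]
Apply Lemma~\ref{lem:heis} with $H=H_1$ and $A=H_2$. By \eqref{comm}, \eqref{S1} and \eqref{S2}, we have $\partial_1A+B=\partial_2H_1+c_{12}$. Since $\langle\chi_s,\psi_s\rangle=\zeta(r)$ for all $s$, we obtain
\[
\dot\zeta=i\zeta\int_0^1c_{12}\,ds .
\]
The function $\zeta$ is Lipschitz, so integration in $r$ proves the claim.
\end{proof}

\subsection{The Space of Cauchy Curves}

Call two Cauchy curves \emph{adjacent} if they coincide outside a compact set. In a closed space-time any two are adjacent. The next lemma collects essentially known facts \cite{BGS,BS}, in the form we need.

\begin{lemma}\label{lem:geo}
Let $\Sigma$ be a Cauchy curve of $M$, and let $\Lambda=\R$ or $\T$ according as $M$ is open or closed.
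\begin{enumerate}
\item[(a)] $M$ is conformal to an open subset of $(\R\times\Lambda,\,dt^2-dz^2)$, with $\Sigma=\{t=0\}$, that meets each line $z=\mathrm{const}$ in an interval.
\item[(b)] Every Cauchy curve is a smooth graph $t=\tau(z)$ over $\Lambda$ with $|\tau'|<1$. Conversely, such a graph in $M$ is a Cauchy curve if it coincides with one outside a compact set.
\item[(c)] Every acausal finite disjoint union of arcs in $M$ lies in a Cauchy curve adjacent to $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parametrize $\Sigma$ by $\Lambda$. In the closed case we work on the universal cover, where all constructions are $2\pi$-periodic.

(a) Let $z_-(p)$ and $z_+(p)$ be the parameters at which the right-moving and left-moving null curves through $p$ meet $\Sigma$. By transversality, these functions are smooth submersions. Each level set of one is a single null curve, along which the other has non-zero derivative. So $(z_+,z_-)$ is an injective local diffeomorphism onto an open set $D$. Writing $z_\pm=z\pm t$, the metric takes the form $\Theta^2(dt^2-dz^2)$.

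Every null line of the plane meets $D$ in an interval containing its point with $t=0$. Following first one null direction and then the other, we see that $D$ contains with each point $(t_0,z_0)$ the closed triangle with that apex and base $\{0\}\times[z_0-|t_0|,z_0+|t_0|]$. A point that lies causally between two points of $D$ belongs to one of their two triangles. Hence $D$ is causally convex, which proves (a).

(b) Vertical lines in $D$ are inextendible timelike curves, so a Cauchy curve is a graph. For the converse, the closure of the region between the two graphs is compact in $M$. An inextendible timelike curve crosses the given Cauchy curve, and eventually leaves that compact set in both directions. Along it, $t-\tau(z)$ therefore takes both signs. This function is strictly increasing, so it vanishes exactly once.

(c) By acausality, causal convexity of $D$ and compactness, the arcs form the graph of a function with Lipschitz constant less than $1$. This remains true for a slight smooth prolongation $E$ of the arcs. For small $\eps>0$ put
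\begin{align*}
\tau_+(z)&=\min_{(t_0,z_0)\in E}\bigl(t_0+(1-\eps)|z-z_0|\bigr),\\
\tau_-(z)&=\max_{(t_0,z_0)\in E}\bigl(t_0-(1-\eps)|z-z_0|\bigr),
\end{align*}
and $\tau=\max(\tau_-,\min(0,\tau_+))$. This function is $(1-\eps)$-Lipschitz, it is compactly supported or periodic, and its graph contains $E$. It equals $\tau_-$ where it is positive and $\tau_+$ where it is negative. Off $\Sigma$, its graph thus lies within distance $O(\eps)$ of the triangles with apex in $E$. So it lies in $D$ for small $\eps$.

Mollify $\tau$, and glue the result to $\tau$ with a cut-off function that equals one over the original arcs and is supported over the interior of $E$. There the mollifications converge in $C^1$. For fine enough mollification we obtain a smooth graph in $D$ with slope of modulus less than one, and (b) applies.
\end{proof}

Every parametrized Cauchy curve can now be written as $X=(\tau\circ y,y)$ with a diffeomorphism $y$ of $\Lambda$. For $\Lambda=\T$ we lift $y$ to $\R$. Convex combinations of the pairs $(\tau,y)$ of adjacent Cauchy curves are again parametrized Cauchy curves. We refer to this as \emph{linear interpolation}. Propagators are unchanged when the parameter $s$ is reparametrized, so concatenated paths can always be made smooth.

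\begin{proof}[Proof of Theorem~\ref{thm1}]
Existence, uniqueness and unitarity are Lemma~\ref{lem:exist}, and (b) follows from Lemma~\ref{lem:local}.

For (a), lift the two paths so that they start at the same pair $(\tau,y)$. Their final lifts $y$ may differ by a multiple of $2\pi$. In that case, append full rotations of the parameter $x$ to one path. By Lemma~\ref{lem:local}(c) and irreducibility, this multiplies $U$ by a phase, which is independent of $P$ because $n=0$. Linear interpolation now gives a homotopy with fixed ends. Apply Lemmas~\ref{lem:structure} and \ref{lem:consist} with $Y_0=Y_1=1$. As $c_{12}$ does not depend on $P$, (a) follows.

For (c), part (a) allows us to take a path of the form $X_0\circ y_s$, and Lemma~\ref{lem:local}(c) applies.
\end{proof}

\subsection{The Field Equation}

\begin{proof}[Proof of Theorem~\ref{thm2}]
For small $|r|$, $P+rF$ is a potential. Let $U_r$ be its propagator. Equation \eqref{param} gives Bogoliubov's formula $\Phi[F]=iU_0^*\,\partial_rU_r|_{r=0}$ on $Q$. A change of path multiplies all $U_r$ by one and the same phase, so it does not change $\Phi[F]$.

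Put $h=f\circ X$ and $\nu=df(*X')$. The one-form $df\circ*$ has exterior derivative $(\Box_gf)\,\mathrm{vol}_g$, and its pull-back is $(nh'+m\nu)\,ds+\nu\,dx$. With \eqref{lapse}, this gives
\[
\dot h=n\nu+mh',\qquad\dot\nu=(nh'+m\nu)'+n\varrho^2(\Box_gf)\circ X .
\]
Let $A=\Pi(h)-\phi(\nu)$. From \eqref{lin} and $i[V(nq),\Pi(h)]=-V(nh\,\partial_uq)$ we get
\begin{align*}
\dot A+i[H,A]&=-\phi\bigl(n\varrho^2(\Box_gf)\circ X\bigr)-V(nh\,\partial_uq)\\
&=-V\bigl(n\,q_X[(\Box_gf)u+f\partial_uP]\bigr).
\end{align*}
Since $A(0)=A(1)=0$, Lemma~\ref{lem:heis} proves the claim.
\end{proof}

\section{Proofs: Local Covariance}\label{sec:cov}

\subsection{Adjacent Cauchy Curves}\label{sec:adjacent}

We first show that the map $\theta$ in \eqref{theta} is unchanged when the whole move $X_s$ is replaced by $X_s\circ y$, for a diffeomorphism $y$ of $\T$. This covers a change of the embedding of $I_0$.

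Choose a smooth path $y_r$ from the identity to $y$, and consider $X_s\circ y_r$ on $y_r^{-1}(I_0)$, with $(s_1,s_2)=(s,r)$. Its coefficients $n_2=0$ and $m_2=\partial_ry_r/y_r'$ are defined on all of $\T$. Extend $n_1,m_1$ by zero, and extend $q$ smoothly within $\cP_+$. Equations \eqref{S1} and \eqref{S2} hold on $y_r^{-1}(I_0)$ by Lemma~\ref{lem:structure}. They hold elsewhere because there $n_1=m_1=n_2=0$ and $\partial_1m_2=0$. Lemma~\ref{lem:consist} gives $U_1=YU_0Y^*$ up to a phase, where $Y=Y_0=Y_1$ implements $y$ as in \eqref{diff}. Since $\Ad Y$ is the identification used to define $\sA(I)$ and $\sA(\tilde I)$, the map $\theta$ is unchanged.

\begin{lemma}\label{lem:beta}
For adjacent Cauchy curves there are isomorphisms $\beta_{\tilde\Sigma\Sigma}:\sA(\Sigma)\to\sA(\tilde\Sigma)$ with the following properties.
\begin{enumerate}
\item[(a)] $\beta_{\Sigma_3\Sigma_2}\,\beta_{\Sigma_2\Sigma_1}=\beta_{\Sigma_3\Sigma_1}$.
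\item[(b)] If an arc $I$ lies in $\Sigma\cap\tilde\Sigma$, then $\beta_{\tilde\Sigma\Sigma}$ is the identity on $\sA(I)$.
\item[(c)] A local move of an arc $I\subset\Sigma$ turns $\Sigma$ into an adjacent Cauchy curve $\tilde\Sigma$, and $\beta_{\tilde\Sigma\Sigma}=\theta$ on $\sA(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For closed $M$, let $\beta=\Ad U$ for any path of slices from $\Sigma$ to $\tilde\Sigma$. By Theorem~\ref{thm1}(a) and (c), this depends neither on the path nor on the parametrizations.

For open $M$, take a path $X_s:\R\to M$ of parametrized Cauchy curves from $\Sigma$ to $\tilde\Sigma$ that is independent of $s$ outside a compact interval. Linear interpolation provides one. On every sufficiently large arc $I_0\subset\R$ it is a local move. The resulting maps $\theta$ extend one another, as one sees by embedding the larger of two arcs in $\T$. They define $\beta$ on the inductive limit.

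Let $\tilde X_s$ be another such path. Composing it with a fixed diffeomorphism of $\R$ does not change the result, by the argument preceding the lemma. So we may assume $\tilde X_0=X_0$. Then $\tilde X_1$ and $X_1$ differ by a compactly supported diffeomorphism. We append a path of such reparametrizations, which induces the identity of $\sA(\tilde\Sigma)$ by Lemma~\ref{lem:local}(c). Now linear interpolation gives a homotopy with fixed ends that is constant outside a compact interval. Restrict it to a larger arc, embed that arc in $\T$, and extend the lapses and shifts by zero. By Lemmas~\ref{lem:structure} and \ref{lem:consist}, the two propagators agree up to a phase. So $\beta$ is well defined.

Part (a) follows by concatenating paths. For (b), interpolate the two graphs linearly, with parameter $x=z$. Then $n=m=0$ over $I$, and Lemma~\ref{lem:local}(a) applies. For (c), note that $z$ increases strictly along each moving arc, between fixed end values. Replacing $I$ by the moving arc therefore gives a path of Cauchy curves, by Lemma~\ref{lem:geo}(b). We may use this path to compute $\beta$.
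\end{proof}

\subsection{Construction of the Functor}

Let $I$ be an arc in $M$ and $\Sigma$ any Cauchy curve. By Lemma~\ref{lem:geo}(c), there is a Cauchy curve $\Sigma_1\supset I$ adjacent to $\Sigma$. Define
\[
j^I_\Sigma=\beta_{\Sigma\Sigma_1}\big|_{\sA(I)}:\ \sA(I)\to\sA(\Sigma).
\]
By Lemma~\ref{lem:beta}(a) and (b), this does not depend on $\Sigma_1$. In particular, it is compatible with inclusions of arcs, and it is the inclusion map if $I\subset\Sigma$. By Lemma~\ref{lem:beta}(a) and (c), every local move from $I$ to $\tilde I$ satisfies
\begin{equation}\label{move}
j^{\tilde I}_\Sigma\,\theta=j^I_\Sigma .
\end{equation}

Let $\iota:M\to M'$ be a morphism. By causal convexity, it maps acausal sets to acausal sets. It therefore maps local moves to local moves. These have the same $n,m,q$, and so the same $\theta$. For Cauchy curves $\Sigma\subset M$ and $\Sigma'\subset M'$ we define an injective unital $*$-homomorphism $\alpha^\iota_{\Sigma'\Sigma}:\sA(\Sigma)\to\sA(\Sigma')$ as follows.
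\begin{itemize}
\item If $M$ is open, let it be $j^{\iota I}_{\Sigma'}$ on $\sA(I)$ for each arc $I\subset\Sigma$. These maps are compatible and isometric, so they extend to the inductive limit.
\item If $M$ is closed, then $\iota\Sigma$ is a spacelike acausal circle. The coordinate $z$ of $M'$ increases along it, so $M'$ is closed and $z:\iota\Sigma\to\T$ is a covering. By acausality and Lemma~\ref{lem:geo}(a), this covering is injective. Thus $\iota\Sigma$ is a Cauchy curve, by Lemma~\ref{lem:geo}(b). We set $\alpha^\iota_{\Sigma'\Sigma}=\beta_{\Sigma',\iota\Sigma}$, identifying $\sA(\Sigma)$ with $\sA(\iota\Sigma)$.
\end{itemize}

\begin{lemma}\label{lem:functor}
For every arc $I$ in $M$,
\begin{equation}\label{natural}
\alpha^\iota_{\Sigma'\Sigma}\,j^I_\Sigma=j^{\iota I}_{\Sigma'} .
\end{equation}
For every further morphism $\iota':M'\to M''$ and Cauchy curve $\Sigma''\subset M''$,
\begin{equation}\label{compose}
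\alpha^{\iota'}_{\Sigma''\Sigma'}\,\alpha^\iota_{\Sigma'\Sigma}=\alpha^{\iota'\iota}_{\Sigma''\Sigma}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\Sigma_1\supset I$ adjacent to $\Sigma$, and a path from $\Sigma_1$ to $\Sigma$ as in Lemma~\ref{lem:beta}.

If $M$ is closed, the image path has the same Hamiltonians. So $\beta_{\Sigma\Sigma_1}=\beta_{\iota\Sigma,\iota\Sigma_1}$, and \eqref{natural} follows from Lemma~\ref{lem:beta}(a).

If $M$ is open, the path restricts to a local move from an arc $I_1\supset I$ to an arc $I_2\subset\Sigma$, and $j^I_\Sigma$ is a restriction of its map $\theta$. Applying \eqref{move} in $M'$ to the image of this move gives
\[
\alpha^\iota_{\Sigma'\Sigma}\,\theta=j^{\iota I_2}_{\Sigma'}\,\theta=j^{\iota I_1}_{\Sigma'} .
\]
Restriction to $\sA(I)$ proves \eqref{natural}.

By \eqref{natural}, both sides of \eqref{compose} equal $j^{\iota'\iota I}_{\Sigma''}$ on $\sA(I)$ for every arc $I\subset\Sigma$. If $M$ is open, the union of these algebras is norm dense in $\sA(\Sigma)$. If $M$ is closed, they generate $\sA(\Sigma)$ as a von Neumann algebra, and all three maps are normal. In both cases \eqref{compose} follows.
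\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $\sA(M)$ consist of the families $(A_\Sigma)$, indexed by the Cauchy curves of $M$, with $A_\Sigma\in\sA(\Sigma)$ and
\[
A_{\tilde\Sigma}=\alpha^{\rm id}_{\tilde\Sigma\Sigma}(A_\Sigma)\qquad\text{for all }\Sigma,\tilde\Sigma .
\]
Since $\alpha^{\rm id}_{\Sigma\Sigma}$ is the identity, \eqref{compose} shows that each projection $A\mapsto A_\Sigma$ is a $*$-isomorphism. Let $j_\Sigma$ be its inverse. Define
\[
\bigl(\sA(\iota)A\bigr)_{\Sigma'}=\alpha^\iota_{\Sigma'\Sigma}(A_\Sigma).
\]
By \eqref{compose}, this is independent of $\Sigma$, lies in $\sA(M')$, and is functorial.

Put $j_I(A)=(j^I_\Sigma A)_\Sigma$. By \eqref{natural}, this lies in $\sA(M)$ and satisfies (c). Part (d) follows from \eqref{move} and the definition of $\beta$.

For (a), neither image can contain a Cauchy curve of $M$, so $M_1$ and $M_2$ are open. Let $I_1,I_2$ be arcs in Cauchy curves of $M_1,M_2$. The disjoint union $\iota_1I_1\cup\iota_2I_2$ is acausal, so it lies in one Cauchy curve of $M$ by Lemma~\ref{lem:geo}(c). On that curve the two algebras commute, by the Weyl relations. Norm density gives (a).

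For (b), let $\Sigma$ be a Cauchy curve of $M$. Every inextendible timelike curve of $M'$ meets $\iota M$. By causal convexity it does so in a connected piece, and this piece is inextendible in $\iota M$. The curve thus meets $\iota\Sigma$ exactly once. So $\iota\Sigma$ is a Cauchy curve of $M'$, and $\alpha^\iota_{\iota\Sigma,\Sigma}$ is the identification of $\sA(\Sigma)$ with $\sA(\iota\Sigma)$. Hence $\sA(\iota)$ is onto.
\end{proof}

\section{Conclusions}\label{sec:concl}

The Tomonaga--Schwinger equation of the $P(\phi)_2$ model is consistent without any cut-off. It yields a locally covariant theory on all two-dimensional globally hyperbolic space-times, at every coupling. Two cancellations make this possible. The singular terms drop out of the commutator of any two Hamiltonians of the same slice. The remaining Wick ordering term is then compensated by ordering with respect to proper distance.

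Several questions remain. We obtained the space-time smeared Wick powers as quadratic forms on closed space-times, and did not study their self-adjointness. We did not select preferred states or examine a microlocal spectrum condition. It would also be of interest to carry the method over to models that need renormalization beyond Wick ordering, such as the two-dimensional Yukawa model.

\end{document}
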